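# Weighted $\ell_p$-norm Solvers in Nearly-Linear Work and Polylogarithmic Depth via Sparse Dictionaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give parallel high-accuracy algorithms for weighted $(\ell_2^2+\ell_p^p)$ flow and voltage problems. For every $1<p<\infty$, with $\bar p=\max\{p,p/(p-1)\}$, they reduce the error by a factor $\varepsilon$ in $\tilde O(\bar p\,m\log\frac1\varepsilon)$ work and $\tilde O(\bar p\log\frac1\varepsilon)$ depth. The graph may have any density, and the weights may be arbitrary non-negative reals. Thus for polylogarithmic $\bar p$ and quasi-polynomial accuracy, both work and depth are optimal up to logarithmic factors. Previous high-accuracy algorithms for $p\neq2$ had polynomial depth. We also show that a polynomially better dependence of the depth on $p$ would beat breadth-first search for bounded-hop directed reachability. Our main tool is a sparse dictionary of bump functions in which every voltage vector has a low-energy expansion.

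## 1. Introduction

Let $G=(V,E)$ be an undirected graph with $n$ vertices, $m$ edges and edge-vertex incidence matrix $B$. Many optimization problems on $G$ take one of two dual forms,
$$\min_{B^\top f=d}\ \mathrm{cost}(f)\qquad\text{or}\qquad \min_x\ d^\top x+\mathrm{cost}'(Bx).$$
Weighted $\ell_1$, $\ell_2$ and $\ell_\infty$ costs on the flow $f$ give transshipment, electrical flow and maximum flow. The $\ell_2$ case can be solved to high accuracy in nearly-linear time [ST04], and even in nearly-linear work and polylogarithmic depth [PS14].

For other exponents, iterative refinement [AKPS19, APS19] reduces high accuracy to a sequence of crude solves of mixed $\ell_2^2+\ell_p^p$ problems. Kyng et al. [KPSW19] used it to reach almost-linear time for large $p$ and unit $\ell_p$-weights. Adil, Bullins, Kyng and Sachdeva [ABKS21] allowed quasi-polynomially bounded weights. They obtained time $p(m^{1+o(1)}+n^{4/3+o(1)})\log^2\frac1\varepsilon$ for flows and voltages when $p=\omega(1)$. This is the result that we improve.

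Sequential algorithms have advanced since then. Chen et al. [CKL+22] solve convex flow problems, including weighted $p$-norm flows, in $m^{1+o(1)}$ time. Wice [Wic26] solves minimum-cost flow in nearly-linear time, and separable convex costs with bounded data reduce to that problem by scaling [HS90]. These algorithms perform long chains of dependent updates. Methods built on linear solves parallelize better, but they use about $n^{(p-2)/(3p-2)}$ solves in sequence for fixed $p>2$ [JLS22].

Small depth is known at low accuracy. Transshipment [Li20, ASZ20, RGH+22] and maximum flow [AKL+24] have $(1+\varepsilon)$-approximations in $\tilde O(m)$ work and $\tilde O(1)$ depth, up to $\mathrm{poly}(1/\varepsilon)$ factors. For undirected minimum-cost flow, which mixes two norms, Haeupler et al. [HJL+25] achieve $m^{1+o(1)}$ work and $m^{o(1)}$ depth. Theirs is the closest parallel result to ours.

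In this paper we extend the guarantee of [PS14] to all weighted mixed $\ell_2^2+\ell_p^p$ problems with $1<p<\infty$, at the price of one factor $\bar p$.

**Preconditioning by dictionaries.** The algorithms of [ABKS21] replace the graph by a sparsifier and lose a factor $m^{O(1/(p-1))}$. We keep the graph and change coordinates instead. Sherman's congestion approximators [She13] can be read in this way: they express every voltage through a fixed family of cuts, a view that is explicit in [Wic26]. We build such a family for objectives that involve both capacities and lengths.

## 2. Our Results

**Mixed $\ell_2$-$\ell_p$-norm flows.** Given non-negative diagonal matrices $R,S$, a gradient $g$ and demands $d$, the flow problem is
$$\min_{B^\top f=d}\ g^\top f+\|R^{1/2}f\|_2^2+\|Sf\|_p^p.\tag{1}$$

**Mixed $\ell_2$-$\ell_p$-norm voltages.** With the same kind of data, the voltage problem is
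$$\min_x\ d^\top x+\|R^{1/2}Bx\|_2^2+\|SBx\|_p^p.\tag{2}$$

**Accuracy and model.** We assume that the minimum is finite and that no vertex is isolated. The *gap* of a feasible point is its objective value minus the minimum.

Like [ABKS21], we count operations on real numbers. We use a randomized PRAM with unit-cost arithmetic, comparisons, powers, logarithms, rounding, and uniform and Gaussian samples. We do not analyze bit complexity. The notation $\tilde O$ hides a power of $\log(m\bar p)$ whose exponent is a large absolute constant.

**Theorem 2.1 (Parallel Flow Result).** *Let $1<p<\infty$ and $0<\varepsilon\le\frac12$. Suppose we are given an instance of (1) with arbitrary real entries, a feasible point, and an upper bound $\zeta_0$ on its gap. A Las Vegas algorithm returns a feasible point with gap at most $\varepsilon\zeta_0$. With high probability it uses $\tilde O(\bar p\,m\log\frac1\varepsilon)$ work and $\tilde O(\bar p\log\frac1\varepsilon)$ depth.*

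**Theorem 2.2 (Parallel Voltage Result).** *The same holds for Problem (2).*

The bound $\zeta_0$ need not be supplied. If the true initial gap is $\zeta^*>0$, we reach gap $\varepsilon\zeta^*$ after adding $\log(2+|\log\zeta^*|)$ to $\log\frac1\varepsilon$ in both bounds.

For $\bar p$ larger than polylogarithmic, our work exceeds what [Wic26] gives sequentially on bounded data. Section 5 shows why the factor $p$ in the depth is hard to reduce.

**Dictionary result.** A *network* is a multigraph with capacities $u_e>0$ and lengths $\ell_e>0$. It is *$N$-bounded* if $n,m\le N$ and $u_e,\ell_e\in[1/N,N]$. We take $N$ to be at least a large constant, and for such networks $\tilde O$ hides powers of $\log N$. Write $\nabla_ex=(Bx)_e$, and define the *energy*
$$\mathcal E(x)=\sum_e u_e\,(|\nabla_ex|-\ell_e)_+ .$$

**Theorem 2.3 (Dictionary Result).** *For an $N$-bounded network, in $\tilde O(m)$ work and $\tilde O(1)$ depth, we can compute functions $\varphi_j$ on $V$ such that the following holds with high probability for some $K=\tilde O(1)$. Each vertex lies in at most $K$ supports, and each $x$ with $\|x\|_\infty\le N^2$ has an expansion*
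$$x=\sum_ja_j\varphi_j,\qquad \|a\|_\infty\le K,\qquad \sum_j|a_j|\,\mathcal E(\varphi_j)\le K\,\mathcal E(x).\tag{3}$$

**Techniques.** For each amplitude $h$ we build a tree of partitions of unity. It is a version of Räcke's hierarchy [Räc02, RST14] with gradual boundaries, related to the moving cuts of [HRG22]. The dictionary consists of products of functions from adjacent amplitudes. Similar products occur in transshipment preconditioners [RGH+22].

The trees are built by the cut-matching game [KRV09] with fake edges [CGL+20], and by boundary-linked trimming [SW19, GRST21]. As in [RGH+22, LRW25], the finished part of the structure preconditions the flow problems needed for the next part. The quality of that preconditioner affects only the running time, so losses do not multiply from one tree to the next.

## 3. Main Algorithm

We call an algorithm *fast* if it uses $\tilde O(m)$ work and $\tilde O(1)$ depth. Sorting, prefix sums, minimum spanning forests and standard computations on trees are fast. We prove Theorems 2.1 and 2.2 through one common problem.

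**Definition 3.1.** Let $\mathcal S$ be the cycle space $\ker B^\top$ or the cut space $\operatorname{im}B$ of a multigraph. Given $y^0$, $c$, weights $s_e\ge0$ and exponents $p_e>1$, we consider
$$\min_{y\in y^0+\mathcal S}\ F(y)=\langle c,y\rangle+\sum_e\phi_e(y_e),\qquad \phi_e(t)=s_e|t|^{p_e}.\tag{4}$$

Subdividing each edge turns (1) into (4), with exponents $2$ and $p$. Doubling each edge does the same for (2), where $c$ is any flow that routes $d$.

**Fact 3.2 (Forest basis).** *Given radii $b_e\in(0,\infty]$, there are $I\subseteq E$ and vectors $\chi^e\in\mathcal S\cap\{0,\pm1\}^E$, $e\in I$, with two properties. Every $\Delta\in\mathcal S$ equals $\sum_{e\in I}\Delta_e\chi^e$, and $\chi^e$ is supported on edges of radius at least $b_e$.*

For the cycle space, take the fundamental cycles of a maximum spanning forest. For the cut space, take the fundamental cuts of a minimum spanning forest. For a vector $g$, put $\bar g_e=\langle g,\chi^e\rangle$ on $I$ and $\bar g_e=0$ elsewhere. Then $g-\bar g\perp\mathcal S$. Computing $\bar g$ and forming combinations of the $\chi^e$ are fast.

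We may assume that all $s_e>0$. To see this, give radius $\infty$ to the edges with $s_e=0$ and radius $1$ to the others. Since $F$ is bounded below, $\bar c$ vanishes on the former edges. We can therefore project them out, which leaves the cycle or cut space of a minor, and lift solutions with the forest basis.

The following residual solver is proved in Appendix C.

**Theorem 3.3 (Residual solver).** *Let $\gamma_e:\mathbb R\to[0,\infty]$ be even, convex and lower semicontinuous, with $\gamma_e(0)=0$. Suppose we are given the numbers $t_{e,k}=\max\{t:\gamma_e(t)\le2^{-k}\}\in(0,\infty)$ for $0\le k\le\lceil\log_2m\rceil$. A fast algorithm finds a feasible point of*
$$\max\Big\{\langle g,\Delta\rangle:\ \Delta\in\mathcal S,\ \sum_e\gamma_e(\Delta_e)\le1\Big\}$$
*whose value is within a factor $\alpha=O(\log m)$ of the optimum. It succeeds with high probability and detects failure.*

A *$\zeta$-step* from a feasible $y$ returns a feasible $y'$ with $F(y')\le F(y)$, such that $F(y')\le F(y)-\zeta/2$ or $\mathrm{gap}(y')\le\zeta/2$. Our algorithm is a sequence of such steps with $\zeta=\zeta_0,\zeta_0/2,\zeta_0/4,\dots$. Below, $y+\Delta^*$ is the minimizer, and
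$$D_e(\delta)=\phi_e(y_e+\delta)-\phi_e(y_e)-\phi_e'(y_e)\delta .$$

### 3.1 Exponents above two

**Lemma 3.4.** *If $2\le p_e\le P$ for all $e$, a $\zeta$-step needs $O(P\alpha^2)$ calls to Theorem 3.3.*

*Proof.* Write $p=p_e$. Lemma B.1 of [APS19] states that
$$\tfrac p8|y_e|^{p-2}\delta^2+2^{-p-1}|\delta|^p\le D_e(\delta)/s_e\le2p^2|y_e|^{p-2}\delta^2+p^p|\delta|^p .$$
Set $\gamma_e(\delta)=2s_e\max\{2p^2|y_e|^{p-2}\delta^2,\ p^p|\delta|^p\}$ and $\Gamma=32P$. Since $128p\le16^p$,
$$\Gamma\gamma_e(\delta/\Gamma)\le D_e(\delta)\le\gamma_e(\delta).$$
Let $\nu=\zeta/(2\Gamma)$. Call the residual solver with $g=-\nabla F(y)$ and the functions $\gamma_e/\nu$.

Suppose $\mathrm{gap}(y)\ge\zeta/2$. Then $\langle g,\Delta^*/\Gamma\rangle\ge\nu+\sum_e\gamma_e(\Delta_e^*/\Gamma)$. Scaling $\Delta^*/\Gamma$ down to value $\nu$ makes it feasible, so the solver returns value at least $\nu/\alpha$. Hence we may stop whenever it returns less.

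Otherwise let $\Delta$ be its output, and move to $y+\Delta/(2\alpha)$. Since $\gamma_e(\eta\delta)\le\eta^2\gamma_e(\delta)$ for $0\le\eta\le1$, the objective drops by at least $\nu/(2\alpha^2)-\nu/(4\alpha^2)$. After $\lceil4\alpha^2\Gamma\rceil$ repetitions it has dropped by $\zeta/2$. ∎

### 3.2 Exponents below two

Here we add a small proximal term and solve the dual problem.

**Lemma 3.5.** *If $P/(P-1)\le p_e\le2$ for all $e$, a $\zeta$-step needs $O(P\alpha^2\log(mP))$ calls to Theorem 3.3.*

*Proof.* Write $p=p_e$ and $\gamma_e(\delta)=s_e\delta^2\max\{|y_e|,|\delta|\}^{p-2}$. Then
$$\gamma_e/(4P)\le D_e\le26\gamma_e .\tag{5}$$
Taylor's formula gives the lower bound, and also the upper bound when $|\delta|\le|y_e|/2$. In the remaining case, $D_e\le13s_e|\delta|^p\le26\gamma_e$.

Apply the lower bound at the minimizer. Changing the base point back to $y$ costs at most a factor $2$, so $\sum_e\gamma_e(\Delta^*_e)\le8P\,\mathrm{gap}(y)$. Let $\zeta'=\min\{\zeta,\mathrm{gap}(y)\}$, and define $b_e>0$ by $\gamma_e(b_e)=8P\zeta$. Since $\gamma_e(\eta\delta)\le\eta\gamma_e(\delta)$ for $0\le\eta\le1$, a multiple $\Delta^\circ$ of $\Delta^*$ lowers $F$ by at least $\zeta'$ and satisfies $|\Delta^\circ_e|\le b_e$.

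Let $g=\nabla F(y)$, and take the forest basis for the radii $b$. If some $|\bar g_e|b_e>209Pm\zeta$, then by (5) one of the moves $\pm b_e\chi^e$ lowers $F$ by $\zeta$, and we are done. Assume otherwise. Let $\hat\Delta$ minimize
$$\hat F(\Delta)=F(y+\Delta)+\sum_er_e\Delta_e^2,\qquad r_e=\frac{\zeta}{4mb_e^2},$$
over $\mathcal S$. Comparison with $\Delta^\circ$ gives $\hat F(\hat\Delta)\le F(y)-\zeta'+\zeta/4$. Comparison with $0$ gives $\langle\bar g,\hat\Delta\rangle+\sum r_e\hat\Delta_e^2\le0$, so $|\hat\Delta_e|\le\mathrm{poly}(mP)\,b_e$.

Consider the dual problem
$$\min_{c+z+z'\in\mathcal S^\perp}\ \sum_e\big(\phi_e^*(z_e)-y_ez_e\big)+\sum_e\frac{z_e'^2}{4r_e}.$$
Its direction space is the orthogonal complement of $\{(\Delta,\Delta):\Delta\in\mathcal S\}$, which is a cut or cycle space. So it is an instance of (4) with exponents in $[2,P]$. Its minimizer is $z_e=\phi_e'(y_e+\hat\Delta_e)$, $z'_e=2r_e\hat\Delta_e$, because this point is feasible and the gradient there is $(\hat\Delta,\hat\Delta)$.

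The point $z_e=\phi_e'(y_e)$, $z'=-\bar g$ is feasible and minimizes the first sum. Its gap is therefore at most $\sum\bar g_e^2/(4r_e)\le\mathrm{poly}(mP)\zeta$. For any $\theta=1/\mathrm{poly}(mP)$, we reach dual gap $\theta^2\zeta/(4m^3)$ with $O(\log(mP))$ steps of Lemma 3.4. Strong convexity in $z'$ then gives $|z_e'/(2r_e)-\hat\Delta_e|\le\theta b_e/m$. Hence $\Delta=\sum_{e\in I}\frac{z'_e}{2r_e}\chi^e$ satisfies $|\Delta_e-\hat\Delta_e|\le\theta b_e$ for all $e$.

Write $\Delta=(1-\theta)\hat\Delta+\theta\Delta'$. Both $\hat\Delta$ and $\Delta'$ lie in $\mathcal S$ and are bounded by $\mathrm{poly}(mP)\,b$, with a polynomial that does not depend on $\theta$. By (5) and the bound on $\bar g$, both have $\hat F$-value within $\mathrm{poly}(mP)\zeta$ of $F(y)$. For small enough $\theta$, convexity gives
$$F(y+\Delta)\le\hat F(\hat\Delta)+\zeta/4\le F(y)-\zeta'+\zeta/2 .$$
Return the better of $y$ and $y+\Delta$. ∎

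### 3.3 Algorithms for flows and voltages

*Proof of Theorems 2.1 and 2.2.* One of the two lemmas applies with $P=\bar p$. A $\zeta$-step from a point with gap at most $\zeta$ leaves gap at most $\zeta/2$. So $\lceil\log_2\frac1\varepsilon\rceil$ steps suffice. Failed calls are repeated. By Markov's inequality, with high probability this at most doubles the number of calls.

Suppose that no bound $\zeta_0$ is given. The gap is zero exactly when $\nabla F(y^0)\perp\mathcal S$, which we can test. Otherwise, call $\zeta$ *low* if a $\zeta$-step from $y^0$ gains at least $\zeta/2$. If $\zeta$ is low then $\zeta^*\ge\zeta/2$, and if not then $\zeta^*\le\zeta$. Doubling and bisection on $j$ find a low $2^j$ with $2^{j+1}$ not low, using $O(\log(2+|\log\zeta^*|))$ steps. Then $\zeta^*\le2^{j+1}\le4\zeta^*$. ∎

## 4. Construction of Dictionaries for Voltages

Fix an $N$-bounded network. For $U\subseteq V$, a *$(U,h)$-dictionary of quality $K$* is a family of functions $\varphi_j:V\to[0,h]$ supported in $U$. We require that each vertex lies in at most $K$ supports, and that (3) holds for every $x$ supported in $U$ with $\|x\|_\infty\le h$.

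Let $\operatorname{vol}U$ be the sum of the unweighted degrees in $U$. An algorithm is *fast on $U$* if it uses $\tilde O(\operatorname{vol}U)$ work and $\tilde O(1)$ depth.

**Definition 4.1.** An *$h$-tree of quality $Q$* is a rooted tree whose nodes $C$ carry nonzero functions $\psi_C:V\to[0,1]$, subject to the following conditions.

1. The root carries the constant $1$, each internal node carries the sum of its children's functions, and each leaf function is supported on one vertex.
2. Each vertex lies in at most $Q$ supports. In particular, the depth is less than $Q$.
3. Define the *price* $\beta_C=\sum_eu_e(|\nabla_e\psi_C|-Q\ell_e/h)_+$. For every $x$, one can *mark* nodes of total price at most $Q\mathcal E(x)/h$ so that, when marked nodes are cut from their parents, $x$ varies by at most $h$ over the leaves of each component.

Let $h_i=2^i/N$. The star whose leaves are the vertex indicators is an $h_0$-tree. All its prices are zero, and we always mark all its leaves.

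**Lemma 4.2.** *Suppose we have this star and $h_i$-trees of quality $Q=\tilde O(1)$ for $1\le i\le k=O(\log N)$. After fast preprocessing, for any $U$ we can compute a $(U,h_k)$-dictionary of quality $O((k+1)Q^3)$, fast on $U$.*

*Proof.* **Pruning one tree.** Call a leaf *outside* if its vertex is not in $U$. Set $\mu(C)=\infty$ for outside leaves and $\mu(C)=0$ for other leaves. For internal nodes, set
$$\mu(C)=\sum_{C'\text{ child of }C}\min\{\beta_{C'},\mu(C')\}.$$
Call $C$ *heavy* if $\mu(C)\ge\beta_C$, and *light* otherwise. The root and all outside leaves are heavy.

Put $\hat\psi_C=\psi_C$ at leaves. At an internal node, let $\hat\psi_C$ be the sum of $\hat\psi_{C'}$ over its light children. For any numbers $z_C$, telescoping from each leaf up to the first heavy node gives
$$\sum_{\text{leaves}}z_C\psi_C=\sum_{\text{heavy}}z_C\hat\psi_C+\sum_{\text{light}}(z_C-z_{\mathrm{parent}(C)})\hat\psi_C.\tag{6}$$

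Suppose $C$ is not an outside leaf. Then $\hat\psi_C$ is supported in $U$. It equals $\psi_C$ minus the functions of the highest heavy proper descendants of $C$, and their prices sum to $\mu(C)$. At most $2Q$ of these functions vary across any edge, so in the $i$-th tree
$$\hat\beta_C:=\sum_eu_e\big(|\nabla_e\hat\psi_C|-2Q^2\ell_e/h_i\big)_+\le\beta_C+\mu(C).$$
Let $\mathcal A_i$ consist of these functions and one extra member, the constant $\mathbf 1$. Let $\mathcal A_{k+1}=\{\mathbf 1\}$. Our dictionary is
$$\Big\{\tfrac{h_i}{4Q^2}\,\psi\psi'\ :\ 0\le i\le k,\ \psi\in\mathcal A_i,\ \psi'\in\mathcal A_{i+1},\ (\psi,\psi')\ne(\mathbf 1,\mathbf 1)\Big\},$$
with zero products omitted. Each vertex lies in $O((k+1)Q^2)$ supports.

Only nodes whose support meets $U$ need to be visited. Every other node has the value of $\mu$ that it has for $U=\emptyset$. We precompute those values and their sums over children, and correct the sums at visited nodes.

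**Expanding $x$ at one scale.** Let $x$ be supported in $U$ with $\|x\|_\infty\le h_k$, and mark the $i$-th tree for $x$. Label a component $0$ if it contains an outside leaf or no leaf. Otherwise label it with the value of $x$ at one of its leaves. Let $\chi_{i,c}$ be the sum of the leaf functions with label $c$, and put $\chi_{k+1,0}=\mathbf 1$. For each $i$ these functions form a partition of unity, and $|x-c|\le h_i$ on the support of $\chi_{i,c}$.

For $c\ne0$, expand $\chi_{i,c}$ by (6), with $z$ the indicator of label $c$. Expand $\chi_{i,0}$ as $\mathbf 1-\sum_{c\ne0}\chi_{i,c}$. The coefficients of any one member of $\mathcal A_i$ have absolute values summing to at most $4$ over all $c$. Call the member *used* if one of them is nonzero.

A used light node is marked, and has $\hat\beta_C\le2\beta_C$. A used heavy node has $\hat\beta_C\le2\mu(C)$ and a nonzero label. Its component contains no outside leaf, so by induction $\mu(C)$ is at most the total price of its marked proper descendants. Therefore
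$$\sum_{\text{used}}\hat\beta_C\le2Q^2\mathcal E(x)/h_i.\tag{7}$$

**Combining the scales.** Let $x_i=\sum_cc\,\chi_{i,c}$. Then $x_0=x$, $x_{k+1}=0$, and
$$x_i-x_{i+1}=\sum_{|c-c'|\le3h_i}(c-c')\,\chi_{i,c}\,\chi_{i+1,c'},$$
because the other products vanish. Substitute the expansions. Only products of used members occur, with coefficients at most $48h_i$ in absolute value. The pair $(\mathbf 1,\mathbf 1)$ arises only from $c=c'=0$, so its coefficient is zero. Thus the dictionary coefficients are at most $192Q^2$.

Finally, $|\nabla_e(\psi\psi')|\le|\nabla_e\psi|+|\nabla_e\psi'|$, and the left side vanishes unless both supports meet $e$. An edge meets at most $2Q+1$ supports in each family. By (7), the dictionary functions used at scale $i$ have total energy at most $(2Q+1)\mathcal E(x)$. Summing over $i$ proves (3). ∎

The next theorem is proved in Appendix A.

**Theorem 4.3.** *There is a fixed $Q=\tilde O(1)$ with the following property. Let $1/N\le h\le2N^2$. Suppose that for every $U$, a $(U,h/2)$-dictionary of quality $K=\tilde O(1)$ can be computed fast on $U$. Then a fast algorithm computes an $h$-tree of quality $Q$ with high probability. The value of $Q$ does not depend on $K$.*

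*Proof of Theorem 2.3.* Start from the star, and alternate Lemma 4.2 and Theorem 4.3 until $h_k\ge N^2$. All trees have the same quality, so all $O(\log N)$ stages obey the same work and depth bounds. Then apply Lemma 4.2 with $U=V$. ∎

## 5. Extensions of Our Results and Open Problems

**Varying exponents.** Section 3 allows a different exponent on every edge, provided that all lie in $[2,P]$ or all lie in $[P/(P-1),2]$. The bounds then hold with $P$ in place of $\bar p$.

**The dependence on $p$.** Ideally the depth would be polylogarithmic in $p$ too. We do not prove this. The following reduction identifies an obstacle to any polynomial improvement.

**Proposition 5.1.** *Consider a digraph with $m$ arcs in which $t$ is either reachable from $s$ in at most $h$ hops or not reachable at all. The two cases can be distinguished by solving one instance of (2) with $O(m)$ edges, $p=8h\ln(8m)$ and $\varepsilon=1/4$.*

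*Proof.* Let $\theta=1/(8h)$. Add a vertex with voltage $z_e$ for each arc, and minimize
$$F=\tfrac14(x_t-x_s)^2-(x_t-x_s)+\sum_{e=(a,b)}\Big(|z_e-x_a|^p+2h\,(z_e-x_b-1+\theta)^2\Big).$$
Up to an additive constant this has the form (2). We have $F\ge-1$ and $(1-\theta)^p\le1/(8m)$. So the point $x=0$, $z_e=1-\theta$ has gap at most $9/8$.

If $t$ is unreachable, let $x$ be the indicator of the unreachable vertices, and let $z_e=x_b+1-\theta$. Then $F\le-5/8$.

Now suppose there is a path of at most $h$ arcs. For an arc on it, write $y=x_b-x_a$ and $r=z_e-x_b-1+\theta$. Since $|1+w|^p\ge w$, the arc's term is at least $y-\theta+r+2hr^2\ge y-1/(4h)$. Summing along the path gives $F\ge-1/4$ everywhere. An additive error of $9/32$ separates the two cases. ∎

So a solver with depth $\tilde O(p^{1-c})$ and work $\tilde O(m)\,\mathrm{poly}(p)$ would decide this problem in depth $\tilde O(h^{1-c})$ and work $\tilde O(m)\,\mathrm{poly}(h)$. Breadth-first search takes $h$ rounds, and we know of no such improvement on it. Nearly-linear work and polylogarithmic depth for all $p$ would give the same bounds for directed reachability. On sparse graphs, the best depth we know for that problem with almost-linear work is $n^{1/2+o(1)}$ [JLS19].

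**Open questions.** Can the factor $\bar p$ be removed from the work while the depth stays $\tilde O(\bar p\log\frac1\varepsilon)$? Can the trees be built deterministically within the same bounds?

## Appendix A. Construction of Trees

We prove Theorem 4.3. The proof uses the flow solver of Lemma B.2, which does not depend on this appendix.

### A.1 Preliminaries

Let $L=\lceil\log_2N\rceil$, and let $C_0$ be a large integer constant. Define, in this order,
$$J=C_0L^2,\quad T=C_0L,\quad \epsilon=\frac1{C_0JT},\quad D=\frac{C_0L}\epsilon,\quad M=(D+2)T,$$
$$W=32MD,\quad \Omega=C_0LD,\quad Z=164\,\Omega,\quad\Lambda=C_0ZT.$$
The numbers $k_0,k_1,k_2$ below are bounded by polynomials in these parameters. We set $s=h/(4(D+1)(D+2)k_1)$. None of these quantities depends on $K$.

A *measure* $\mu$ is a non-negative vector. We write $|\mu|$ for its total mass and $\mu(z>t)$ for the mass of $\{z>t\}$. The map $\mathrm{clip}$ truncates to $[0,1]$, and $\mathcal E_U$ is the energy of the edges inside $U$. For $\kappa\in\mathbb R^E_{\ge0}$, put $\partial\kappa(v)=\sum_{e\ni v}u_e\kappa_e$.

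**Definition A.1.** A *region* is a pair $\rho:V\to[0,M]$, $\kappa\in\mathbb R_{\ge0}^E$ with $|\nabla_e\rho|\le\ell_e/s+\kappa_e$ for all $e$. Its *support* is $U=\{\rho>0\}$, and its *interior* is $U'=\{\rho>1\}$. A *cell* is a region together with a number $\lambda\in[N^{-9},2N^2]$ and a measure $\nu$ on $U$, such that $\nu\ge\max\{\lambda,\partial\kappa\}$ on $U$ and $|\nu|\le2n\lambda$.

We store these data only on $U$ and its incident edges. For $X:V\to[0,1]$, let $\kappa^X_e=(W|\nabla_eX|-\ell_e/s)_+$ on edges inside $U'$, and $\kappa^X_e=0$ elsewhere.

We use the following *gluing rule*. Suppose that $|\nabla_e\rho|\le a$. Suppose also that $y\ge0$, and that $|\nabla_ey|\le a$ if both ends of $e$ have $\rho>t$. Then $\min\{(\rho-t)_+,y\}$ changes by at most $a$ across $e$. Indeed, if one end has $\rho\le t$, the function is $0$ there and at most $a$ at the other end.

For measures on $U$, write $\mu\prec_k\tau$ if
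$$\mu(z>ks)\le\tau(z>0)+k\,\mathcal E_U(z)/s\qquad\text{for all }z .$$
Adding or composing two such relations adds their indices. Multiplying both sides by $c>0$ multiplies the index by at most $\max\{1,c\}$.

### A.2 Routing or cutting in a region

**Lemma A.2.** *Take a region, measures $\sigma$ on $U'$ and $\tau$ on $U$, a number $S\ge|\sigma|$, and $\theta\in[\epsilon,1/40]$. Assume that $S$, $1/S$ and $|\tau|$ are at most $N^{O(1)}$, and that $\sum_{v\in U}(\partial\kappa(v)-T\tau(v))_+\le S$. Fast on $U$, and with high probability, we find one of the following.*

- ***Cut:*** *a function $X:V\to[0,1]$ supported in $U'$, with $\sigma(X=1)\ge\theta S$, $\tau(X>0)\le4S$ and $|\partial\kappa^X|\le2S/\Lambda$.*
- ***Routing:*** *a measure $\pi$ on $O(\operatorname{vol}U)$ pairs $(a,b)$, with marginals at most $\sigma$ and $3\tau$, with $|\pi|\ge|\sigma|-20\theta S$, and with*
$$\pi(|z_a-z_b|>k_0s)\le k_0\,\mathcal E_U(z)/s\qquad\text{for all }z.\tag{8}$$

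*Proof.* Let $H=Ws/\theta$, $b=4WsS$ and $\delta=\theta/(16WT)$. Add a ground vertex, identify $V\setminus U$ with it, and form the following network. Edges of capacity zero are omitted.

| Edges | Capacity | Length |
|---|---|---|
| edges inside $U'$ | $4W\Lambda u_e$ | $\ell_e/b$ |
| other edges meeting $U$ (*fringe* edges) | $\delta u_e$ | $\ell_e/(\delta b)$ |
| a *sink* edge from each $v\in U$ to ground | $\tau(v)$ | $Ws/b$ |
| a *loss* edge from each $v\in U$ to ground | $b/H$ | $H/b$ |

Use the norms of Appendix B for this network. Suppose $x$ vanishes at the ground and $\|Bx\|_*\le b$. The loss edges force $\|x\|_\infty\le H$. By (9), the energy of $x/b$ in this network is at most $1$, which implies $\mathcal E(\delta x)\le b$. Since $\delta H\le h/2$, the $(U,h/2)$-dictionary expands $\delta x$.

It follows that the functions $\varphi_j/b$, with weights $\mathcal E(\varphi_j)/b$, form a preconditioner of quality $\max\{K/\delta,\,4W\Lambda,\,h/s\}=\tilde O(1)$. The last term ensures that sink and loss edges contribute nothing to condition (P2).

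Apply Lemma B.2(a) to the demand that sends $\sigma$ to the ground. We obtain either such an $x$ with $\langle\sigma,x\rangle\ge b$, or a flow of norm at most $2$.

**The cut.** In the first case, let $X=\mathrm{clip}(x/(Ws)-2)$ on $U'$. From $b\le3WsS+H\sigma(X=1)$ we get $\sigma(X=1)\ge\theta S$. The energy of the sink edges gives $\tau(X>0)\le b/(Ws)=4S$. The energy inside $U'$ gives $\sum u_e\kappa_e^X\le b/(4W\Lambda s)=S/\Lambda$.

**Confining the flow.** In the second case, let $\chi=\min\{\rho,1\}$. Multiply the flow $f_e$ on each original edge by the smaller value of $\chi$ at its ends. This gives a flow $f'$ inside $U$.

Multiply the conservation equation at $v$ by $\chi(v)$, and note that $\chi\sigma=\sigma$. Replacing $\chi(v)f$ by $f'$ causes an error of at most $\sum(\ell_e/s+\kappa_e)|f_e|$, summed over the fringe edges at $v$. The length terms total at most $4b\delta/s\le\theta S$ over all $v$. The other terms sum to at most $2\delta\,\partial\kappa(v)$. The sink edge at $v$ carries at most $2\tau(v)$, and the loss edges together carry at most $2b/H=8\theta S$. By the hypothesis on $\partial\kappa$,
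$$B^\top f'=\sigma-q,\qquad |q_v|\le3\tau(v)+r(v),$$
for some measure $r$ with $|r|\le10\theta S$. Also $|f'_e|\le8W\Lambda u_e$ and $\sum\ell_e|f_e'|\le2b$.

**Extracting pairs.** We decompose $f'$ by shortcutting, following the idea of [AKL+24]. Orient the edges along the flow. Attach to each $v$ a private source of weight $\sigma(v)+(-q_v)_+$ and a private sink of weight $(q_v)_+$. Each arc represents a walk, and we store the length of that walk.

In each round, delete loops and activate each vertex of $U$ independently with probability $1/8$. At an active vertex, splice the arcs coming from inactive vertices with the arcs going to inactive vertices, until one side is exhausted. Doing this by merging prefix sums does not increase the number of arcs.

By Markov's inequality, each vertex loses half of its throughput with probability at least $1/16$. So after $O(L)$ rounds, with high probability, all but $\theta S$ of the source weight lies on direct source-to-sink arcs.

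Scale these walks down so that their starts are dominated by $\sigma$. Weight at least $|\sigma|-\theta S$ remains. Scale them again so that their ends are dominated by $3\tau$, which loses at most $10\theta S$. Delete the walks longer than $H$, which loses at most $2b/H=8\theta S$. The endpoints of the remaining walks define $\pi$.

If $|z_a-z_b|>2H$, the corresponding walk has $\sum(|\nabla_ez|-\ell_e)_+>H$. Hence $\pi(|z_a-z_b|>2H)\le8W\Lambda\,\mathcal E_U(z)/H$. This is (8) with $k_0=\max\{2W/\epsilon,8\Lambda\}$. ∎

### A.3 Cut-matching

**Lemma A.3.** *Given a cell, we find one of the following, fast on $U$ and with high probability.*

1. *A function $X_0:V\to[0,1]$ supported in $U'$, with $\nu(X_0=1)\ge\epsilon|\nu|$, $\nu(X_0>0)\le\frac58|\nu|$ and $|\partial\kappa^{X_0}|\le2|\nu|/\Lambda$.*
2. *A set $A\subseteq U'$ with $\nu(U'\setminus A)\le160\epsilon J|\nu|$, such that for every $x$ there is a number $c$ with $\nu(A\cap\{|x-c|>Jk_0s\})\le4Jk_0\,\mathcal E_U(x)/s$.*

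*Proof.* We may assume $U'\neq\emptyset$. We build $\nu$-reversible Markov matrices $P_1,\dots,P_J$ on $U'$. Let $p_v$ be row $v$ of the current product $P_t\cdots P_1$. Let $p_\infty$ be $\nu|_{U'}$ normalized to mass $1$, and put $\Psi=\sum_v\nu(v)\|p_v-p_\infty\|_2^2$.

In each round, draw a standard Gaussian vector $g$, and compute $y_v=\langle p_v,g\rangle$ by applying the factors in turn. Let $y_*$ be a $\nu$-median of $y$ on $U'$. The *source side* is whichever of $\{y>y_*\}$ and $\{y<y_*\}$ contributes more to $\sum\nu(v)(y_v-y_*)^2$. The *sink side* is the rest of $U'$.

Apply Lemma A.2 with $\sigma=\nu$ on the source side, $\tau=32\nu$ on the sink side, $S=|\nu|$ and $\theta=\epsilon$. A cut gives outcome 1.

Otherwise extend $\pi$ so that its first marginal is exactly $\sigma$. We do this by pairing the unmatched mass with $\nu$ on the sink side, using prefix sums. These *fake* pairs have mass at most $20\epsilon|\nu|$. The next Markov matrix $P$ moves from $a$ to $b\ne a$ with probability $(\pi(a,b)+\pi(b,a))/(200\nu(a))$.

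This chain stays in place with probability at least $1/2$, so its spectrum lies in $[0,1]$ and $\|Pz\|_\nu^2\le\langle z,Pz\rangle_\nu$. Hence $\Psi$ drops by at least $\frac1{200}\sum\pi(a,b)\|p_a-p_b\|_2^2$. Every pair straddles the median, so
$$\sum\pi(a,b)(y_a-y_b)^2\ge\tfrac12\sum_v\nu(v)\langle p_v-p_\infty,g\rangle^2 .$$
The sum on the right has mean $\Psi$ and second moment at most $3\Psi^2$. By the Paley–Zygmund inequality, it is at least $\Psi/2$ with probability at least $1/12$. With probability $0.99$, all pairs satisfy $(y_a-y_b)^2\le O(L)\|p_a-p_b\|_2^2$.

So each round multiplies $\Psi$ by $1-1/O(L)$ with constant probability, and never increases it. After $J$ rounds, $\Psi\le N^{-5}|\nu|$ with high probability. Since $\nu(v)\ge|\nu|/(2n)$, this gives $\|p_v-p_\infty\|_1\le1/8$ for all $v$.

Consider the walk that takes the steps $P_J,\dots,P_1$. Let $A$ be the set of starting points from which it uses a fake pair with probability at most $1/8$. These probabilities take $J$ sparse multiplications to compute. Started from $\nu$, the walk is stationary, so at each step it uses a pair with mass at most that pair's $\pi$-weight. Markov's inequality now bounds $\nu(U'\setminus A)$ as claimed.

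Given $x$, let $c$ be its $\nu$-median on $U'$. Suppose $v\in A$ and $x_v>c+Jk_0s$. With probability at least $1/4$, the walk from $v$ avoids fake pairs and ends in $\{x\le c\}$. It then uses a real pair with $|x_a-x_b|>k_0s$. The case $x_v<c-Jk_0s$ is symmetric. Summing (8) over the rounds gives outcome 2. ∎

### A.4 Trimming

**Lemma A.4.** *Given a cell, we find a function $Y:V\to[0,W]$ with the properties below, fast on $U$ and with high probability. Put $\kappa'_e=(|\nabla_eY|-\ell_e/s)_+$ on edges inside $\{\rho>T\}$, and $\kappa_e'=0$ elsewhere. Put $\nu'=\partial\kappa'$ and $U^*=\{\rho>T,\ Y>0\}$.*

- *(a) $|\nu'|\le3|\nu|/\Lambda$ and $\nu'\prec_{k_1}(82/Z)\,\nu$.*
- *(b) $\nu(Y<W-T)\le0.7|\nu|$.*
- *(c) In outcome 1 of Lemma A.3, $\nu(U^*)\le(1-\epsilon)|\nu|$. In outcome 2, for every $x$ there is a number $c$ with*
$$2(\nu+\nu')\big(U^*\cap\{|x-c|>k_1s\}\big)\le k_1\mathcal E_U(x)/s .$$

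*Proof.* Run Lemma A.3, and set $X_0=0$ in outcome 2. We will choose $X_1,\dots,X_{T-1}$. Define
$$Y_0=W,\qquad Y_{t+1}=\min\{(Y_t-1)_+,\,W(1-X_t)\},\qquad\rho_t=\min\{(\rho-t)_+,\,Y_t\},$$
and let $Y=Y_T$. Then $\rho_{t+1}=\min\{(\rho_t-1)_+,W(1-X_t)\}$. By the gluing rule, $\rho_t$ forms a region with $\kappa+\sum_{i<t}\kappa^{X_i}$, where $\kappa^{X_i}$ refers to the interior of $\rho_i$. Call its support $U_t$, so that $U_T=U^*$.

Let $S_t=(79/80)^{t-1}|\nu|/(10^4T)$. We maintain measures $\sigma_t,\tau_t$ on $U_t$ with
$$\sigma_t+\tau_t=\nu+Z\sum_{i<t}\partial\kappa^{X_i}\ \text{ on }U_t,\qquad|\sigma_t|\le S_t .$$
Initially $\tau_1$ is $\nu|_{U_1}$ in outcome 1 and $\nu|_A$ in outcome 2. The bound on $|\sigma_1|$ holds by the choice of $\epsilon$ and $\Lambda$.

At step $t$, apply Lemma A.2 to the current region with $S=S_t$ and $\theta=1/40$. The sources are $\sigma_t$ restricted to the interior, and the sinks are $\tau_t/T$. The invariant implies the hypothesis of that lemma.

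- If it returns a cut $X_t$, add $Z\partial\kappa^{X_t}$ to $\sigma_t$, and restrict both measures to $U_{t+1}$. The set $\{X_t=1\}$ is removed, so $|\sigma_{t+1}|\le(1-\frac1{40}+\frac{2Z}\Lambda)S_t\le S_{t+1}$. Also $\nu(X_t>0)\le(1+4T)S_t$.
- If it returns a routing, set $X_t=0$. Move the first marginal of $\pi$ from $\sigma_t$ to $\tau_t$, and restrict both to $U_{t+1}$. Then $|\sigma_{t+1}|\le S_t/2$, and (8) gives $\tau_{t+1}\prec_{k_0}(1+3/T)\tau_t$.

At the end, $|\sigma_T|\le\lambda/2$, while $\sigma_T+\tau_T\ge\lambda$ at every vertex of $U^*$. So $\sigma_T\le\tau_T$.

On edges inside $\{\rho>T\}$, the gluing rule applied to the $Y_t$ gives $\kappa'\le\sum_t\kappa^{X_t}$. This proves the bound on $|\nu'|$. Since $2(1+3/T)^T<41$, it also gives
$$(\nu+Z\nu')|_{U^*}\ \prec_{41Tk_0}\ 41\,\tau_1 .\tag{$*$}$$

An edge with $\kappa'_e>0$ has $\ell_e<Ws$, $\kappa'_e\le W$, and an end in $U^*$. Suppose that one of its ends has $z>2Ws$. Then either both ends have $z>0$, or $u_e\kappa'_e\le u_e(|\nabla_ez|-\ell_e)_+/s$. Hence $\nu'\prec_{2W}2\nu'|_{U^*}$. Together with $(*)$ and $\tau_1\le\nu$, this proves (a).

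A vertex at which every $X_t$ vanishes has $Y=W-T$. The other vertices have $\nu$-mass at most $\frac58|\nu|+5T\sum_tS_t\le0.7|\nu|$. This proves (b).

In outcome 1, $U^*$ avoids $\{X_0=1\}$. In outcome 2, apply $(*)$ to $z=|x-c|-Jk_0s$, which has $\mathcal E_U(z)\le\mathcal E_U(x)$, and then use Lemma A.3. This proves (c). ∎

### A.5 Proof of Theorem 4.3

**The construction.** The root is the cell with $\rho=M$, $\kappa=0$ and $\nu=\lambda=\lambda_0:=N^{-9}$ everywhere. It carries $\psi=1$. A cell with $\lambda\ge N^2$ is *terminal*. Its children are leaves, which carry the restrictions of $\psi$ to single vertices.

For any other cell, apply Lemma A.4 and draw an independent uniform $\vartheta\in[W/4,W/2]$. Create two children with
$$\rho^\pm=\min\{(\rho-T)_+,\,(M\pm(Y-\vartheta))_+\},\qquad\psi^\pm=\psi\cdot\mathrm{clip}\big(\tfrac12\pm(Y-\vartheta)\big).$$
Both receive $\kappa+\kappa'$, the number $\lambda$, and the measure $\nu+\nu'$ restricted to their supports. They are regions by the gluing rule.

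In outcome 2, the plus child is *certified*, and we double its measure and its $\lambda$. The root also counts as certified. Nodes with $\psi=0$ are discarded.

**Depth.** The support of the plus child lies in $U^*$, and that of the minus child lies in $\{Y<W-T\}$. By Lemma A.4, the ratio $|\nu|/\lambda$ grows by a factor of at most $1+3/\Lambda$ at a certified child. At any other child it is multiplied by at most $1-\epsilon/2$.

A path from the root has at most $11L$ doublings. So the ratio stays in $[1,2n]$, the children are indeed cells, and all cells have depth at most $D$.

**Overlap and cost.** Fix $v$, and let $n_i$ be the number of cells at depth $i$ whose support contains $v$. Both children of a cell contain $v$ only if $|Y(v)-\vartheta|<M$. Given the functions $Y$ at that depth, these events are independent, and each has probability at most $q=1/(4D)$.

For $0\le a\le1$ we have $(1+a)(1+qa)\le1+a(1+2q)$. Therefore
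$$\mathbb E\,(1+a)^{n_{i+1}}\le\mathbb E\,\big(1+a(1+2q)\big)^{n_i}.$$
Iterating gives $\mathbb E\,1.5^{n_i}\le2$ for $i\le D$. So with high probability every vertex lies in at most $\Omega$ cells, and thus in at most $2\Omega$ nodes. Processing the cells of each depth in parallel is then fast.

**Prices.** By induction, at depth $i$ the condition $\psi(v)>0$ implies $\rho(v)\ge M-1-iT>T$. Hence $|\nabla_e\psi^\pm|\le|\nabla_e\psi|+\ell_e/s+\kappa_e'$, where the last two terms are needed only if $\psi$ is positive at both ends of $e$. So every cell has $|\nabla_e\psi|\le D\ell_e/s+\kappa_e$.

Define the *weak price* of a node as $\sum_eu_e(|\nabla_e\psi|-D\ell_e/s)_+$. For a cell it is at most $|\nu|$. For a leaf at $v$ below a terminal cell $C$, it is at most $N^2\le\nu_C(v)$.

**Marking.** Fix $x$. Give the root the value $c=0$, and give every other certified cell the value from Lemma A.4(c). Each remaining cell inherits the value of its parent. For a cell $C$ at depth $i$, put
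$$b_C=\nu_C\big(|x-c_C|>(i+1)k_1s\big),\qquad b_C'=\nu'_C\big(|x-c_C|>(i+2)k_1s\big),$$
with $b'_C=0$ if $C$ is terminal.

The overlap bound gives $\sum_C\mathcal E_{U_C}(x)\le\Omega\mathcal E(x)$. So Lemma A.4 implies
$$\sum_{\text{certified}}b_C\le n\lambda_0+\frac{k_1\Omega\mathcal E(x)}s,\qquad\sum_Cb'_C\le\frac{82}Z\sum_Cb_C+\frac{k_1\Omega\mathcal E(x)}s .$$
The measure of a cell consists of the measure of its last certified ancestor and the measures $\nu'$ added since, restricted to its support. Each piece of mass is inherited by at most $\Omega$ cells. Hence
$$\sum_Cb_C\le\Omega\Big(\sum_{\text{certified}}b_C+\sum_Cb'_C\Big).$$
Since $82\Omega/Z=1/2$, we conclude that $\sum_C(b_C+b_C')\le k_2(\mathcal E(x)/s+n\lambda_0)$.

Let $r=(D+2)k_1s$. Mark a certified cell $C$ with parent $P$ if $|c_C-c_P|>2r$. At every vertex, $x$ is then farther than $r$ from one of these two values, so $|\nu_C|\le b_C+2(b_P+b'_P)$. Mark a leaf at $v$ below $C$ if $|x_v-c_C|>r$. The marked nodes have total weak price at most $4k_2(\mathcal E(x)/s+n\lambda_0)$.

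Give each leaf the value of $x$ at its vertex. Values change by at most $2r$ across uncut tree edges. So $x$ varies by at most $4r(D+1)=h$ over the leaves of a component.

Choose $Q\ge\max\{2\Omega,\,(D+1)h/s,\,8k_2h/s\}$, so that prices are at most weak prices. If $\mathcal E(x)/s\ge n\lambda_0$, the total marked price is at most $Q\mathcal E(x)/h$. Otherwise each marked node has weak price at most $8k_2n\lambda_0\le N^{-5}\le\min_eu_e\ell_e/s$. It then satisfies $|\nabla_e\psi|\le(D+1)\ell_e/s$ on every edge, so its price is zero. ∎

## Appendix B. A Multiplicative-Weights Solver for $\ell_1$-$\ell_\infty$ Problems

For a network, define the flow norm $\|f\|=\max\{\max_e|f_e|/u_e,\ \sum_e\ell_e|f_e|\}$. By linear programming duality, its dual norm is
$$\|y\|_*=\min_{t\ge0}\Big(t+\sum_eu_e(|y_e|-t\ell_e)_+\Big).$$
This can be evaluated by sorting. It follows that
$$\|Bx\|_*\le1\ \Longrightarrow\ \mathcal E(x)\le1,\qquad\text{and}\qquad\|Bx\|_*\le1+\mathcal E(x).\tag{9}$$

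For weights $w\ge0$, let $\mathcal P(w)=\{y:\|y\|_\infty\le1,\ \sum w_i|y_i|\le1\}$. The state-dependent weights in the next proof are inspired by the regularizer of [She17].

**Lemma B.1.** *Consider $\mathcal L(y,a)=y^\top Aa+b^\top y+c^\top a$ on $\mathcal P(w')\times\mathcal P(w'')$, where $|b^\top y|\le1$ and $|c^\top a|\le1$ on this domain. Suppose $|A|\le A'+A''$ entrywise, for non-negative matrices with $A'\mathbf 1\le w'$ and $A''^\top\mathbf 1\le w''$. Then we can find a pair with duality gap $O(\epsilon)$ in*
$$O\big(\epsilon^{-3}\log^2((2+\|w'\|_1+\|w''\|_1)/\epsilon)\big)$$
*iterations. Each iteration uses $O(1)$ vector operations and products with these matrices or their transposes.*

*Proof.* We may assume that $\epsilon$ is below a small constant. Write $y=y^+-y^-$ and $a=a^+-a^-$, and collect the four parts in a vector $z$ with entries in $[0,1]$. Give each entry the weight $w_i$ of its original coordinate. There are a skew-symmetric matrix $J$ and a vector $q$ with
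$$\langle Jz+q,\,z-z^*\rangle=\mathcal L(y,a^*)-\mathcal L(y^*,a).$$
Here $|J|\le M+M^\top$, where $M\ge0$ consists of copies of $A'$ and $A''^\top$, and $M\mathbf 1\le2w$. By the dual norm formula, the vector $q'=(|q|-w)_+$ has $\|q'\|_1\le4$.

Let $\Pi(z)$ be the sum of $(\sum_iw_iz_i-1)_+$ over the two players' blocks. Set
$$\delta=\epsilon/(2+\|w\|_1),\qquad \Lambda=1+\ln(1/\delta),\qquad\gamma=\epsilon/\Lambda,\qquad\eta=\epsilon\gamma.$$
Start from $z=\delta\mathbf 1$. In each iteration, take a subgradient $\Pi'(z)$ and compute
$$g=Jz+q+4\Pi'(z),\qquad k=M^\top z+q',\qquad\mu=w+\gamma k.$$
Replace $z_i$ by $z_i(1-\xi_i)$, truncated to $[\delta,1]$, where $\xi_i=\eta g_i/\mu_i$ and $0/0=0$.

We have $|g|\le7w+k$, so $|\xi_i|\le7\epsilon$. With $\varsigma=1+\langle w,z\rangle$, we also have $\|k\|_1\le4\varsigma$.

Fix a feasible pair with positive and negative parts $z^\circ$, and let $z^*=\delta\mathbf 1+(1-\delta)z^\circ$. Then $\Pi(z^*)\le\epsilon$. Both $\sum z_i|g_i|$ and $\sum z_i^*|g_i|$ are $O(\varsigma)$.

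Let $\mathrm{KL}(a,b)=a\ln(a/b)-a+b$, which is at most $\Lambda$ on $[\delta,1]^2$. We track the potential $\sum_i\mu_i\,\mathrm{KL}(z_i^*,z_i)$. It starts at $O(\Lambda)$, because $\mathrm{KL}(z_i^*,\delta)\le\Lambda z_i^*$.

First hold $\mu$ fixed. An update changes the $i$-th divergence by at most $(z_i^*-z_i)\xi_i+z_i^*\xi_i^2$, and truncation can only decrease it. Next, $\mu$ changes in $\ell_1$-norm by at most $2\gamma\sum w_iz_i|\xi_i|\le2\gamma\eta\sum z_i|g_i|$. Altogether the potential changes by at most
$$\eta\langle g,z^*-z\rangle+O(\epsilon\eta\varsigma).$$
Let $\bar z$ be the average of $\lceil\Lambda/(\eta\epsilon)\rceil$ iterates. Summing, and using the convexity of $\Pi$, gives
$$\mathcal L(\bar y,a^*)-\mathcal L(y^*,\bar a)+4\Pi(\bar z)\le O(\epsilon)\,(3+\Pi(\bar z)).$$
Divide each block of $\bar z$ by the maximum of $1$ and its weight. The resulting pair is feasible. Since $|y^\top Aa|\le2$ on the domain, this changes the difference of the first two terms by at most $3\Pi(\bar z)$. So the duality gap is $O(\epsilon)$. ∎

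A *preconditioner of quality $K$* for a network is a matrix $\Phi$ with columns $\varphi_j$, together with weights $\beta_j\ge0$, satisfying the following conditions.

- (P1) Each vertex lies in at most $K$ supports.
- (P2) $\sum_eu_e(|\nabla_e\varphi_j|-K\ell_e)_+\le K\beta_j$ for every $j$.
- (P3) If $\|Bx\|_*\le1$, then $Bx=B\Phi a$ for some $a\in K\mathcal P(\beta)$.

**Lemma B.2.** *Suppose we are given a preconditioner of quality $K=\tilde O(1)$, and $\sum u_e\ell_e+\sum\beta_j\le N^{O(1)}$. Then the following tasks have fast deterministic algorithms.*

- *(a) Given $d\in\operatorname{im}B^\top$, find $f$ and $x$ with $B^\top f=d$, $\|Bx\|_*\le1$ and $\|f\|\le2\langle d,x\rangle$.*
- *(b) Given $g$, find $f$ and $x$ with $B^\top f=0$, $\|f\|\le1$ and $\|g-Bx\|_*\le9\langle g,f\rangle$.*

*Proof.* Let $\mathrm{opt}(d)$ be the least norm of a flow that routes $d$, and let $R(d)=\max_{a\in\mathcal P(\beta)}\langle d,\Phi a\rangle$. Use the variables $f_e/u_e$, with weights $u_e\ell_e$. Split $u_e|\nabla_e\varphi_j|$ into $u_e\min\{|\nabla_e\varphi_j|,K\ell_e\}$ and the remainder. The first parts have row sums at most $2K^2u_e\ell_e$, and the second parts have column sums at most $K\beta_j$. Together with (P3), this gives
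$$R(d)/(3K^2)\le\mathrm{opt}(d)\le KR(d).$$
It also shows that Lemma B.1, after scaling, solves the games below to error $1/\mathrm{poly}(K)$.

Fix a maximum spanning forest for the weights $\min\{u_e,1/\ell_e\}$. Rerouting a flow onto this forest multiplies its norm by at most $m^2$.

(a) Assume $d\neq0$. For a guess $t$, solve the game with payoff $\langle d/t-B^\top f,\Phi a\rangle$, over $\|f\|\le1$ and $a\in\mathcal P(\beta)$, to error $1/(10K)$. Either $x=\Phi a$ satisfies $\langle d,x\rangle>t\|Bx\|_*$, or $\mathrm{opt}(d-tB^\top f)\le t/10$.

Try all powers of $1.1$ in $[R(d)/(6K^2),\,2KR(d)]$. The smallest guess must have the first outcome, and the largest cannot. So some $t$ has the first outcome while $1.1t$ has the second. This gives a normalized $x$ with $\langle d,x\rangle>t$, and a flow of norm at most $1.1t$ whose residual demand has optimum at most $0.11t$.

As in [She13], repeat on the residual $O(\log m)$ times, and then route what remains on the forest. The total norm is at most $2t$.

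(b) Subtract a vector $Bx$ from $g$ so that $g$ vanishes on the forest. Any flow of norm $1$ then has the same inner product with $g$ as some circulation of norm at most $m^2+1$. So $\|g\|_*$ is within a factor $m^2+1$ of $\min_x\|g-Bx\|_*$. If $g=0$, return $f=0$. Otherwise scale so that $\|g\|_*=1$.

Solve the game with payoff $\langle f,g-16KB\Phi a\rangle$ to error $1/4$. This gives
$$\|g-16KB\Phi a\|_*\le\langle g,f\rangle-16K\,R(B^\top f)+\tfrac14 .$$
If the left side is at most $1/2$, replace $g$ by $g-16KB\Phi a$, rescale, and repeat. This happens $O(\log m)$ times.

Otherwise $\langle g,f\rangle\ge1/4$ and $\mathrm{opt}(B^\top f)\le1/16$. Use (a) to find $f'$ with $B^\top f'=B^\top f$ and $\|f'\|\le1/8$. Return $\frac89(f-f')$ and the accumulated potential $x$. ∎

**Corollary B.3.** *On an $N$-bounded network, both tasks have fast algorithms that succeed with high probability and detect failure.*

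*Proof.* Suppose $\|Bx\|_*\le1$. Then $\mathcal E(x)\le1$ and $|\nabla_ex|\le N$. After a shift on each component, $\|x\|_\infty\le N^2$. So the dictionary of Theorem 2.3, with $\beta_j=\mathcal E(\varphi_j)$, is a preconditioner. We abort a run that exceeds its work or depth bound, and we check the output conditions directly. ∎

## Appendix C. Residual Problems with Arbitrary Weights

We prove Theorem 3.3. Let OPT denote the optimum of the residual problem.

**Reducing the range of the weights.** Take the forest basis for the radii $b_e=t_{e,0}$. For $e\in I$, the vectors $\pm b_e\chi^e/m$ are feasible, so $|\bar g_e|b_e\le m\,\mathrm{OPT}$. Let $M=4m^3$, and put $e$ in *class* $j$ if $M^j\le b_e<M^{j+1}$.

Take the vectors of $\mathcal S$ that vanish on all classes below $j$, and restrict them to classes $j$ and $j+1$. Call the resulting space $\mathcal S_j$. It is the cycle or cut space of a minor. These minors have $2m$ edges in total, and their endpoints can be found fast by ancestor queries in the forest.

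Consider the problem of choosing $y^j\in\mathcal S_j$ for all $j$, so as to maximize $\sum_j\langle\bar g,y^j\rangle$ subject to
$$\sum_{j,e}\gamma_e(y^j_e)\le1,\qquad\|y^j\|_\infty\le mM^{j+1}.\tag{10}$$

Its optimum is at least $\mathrm{OPT}/2$. To see this, decompose an optimal $\Delta$ into at most $m$ multiples of cycles or of level-set cuts, all of which agree with $\Delta$ in sign. Let $\Delta^j$ be the sum of the terms whose lowest class is $j$. Then $\|\Delta^j\|_\infty\le mM^{j+1}$. Restrict each $\Delta^j$ to classes $j$ and $j+1$. These restrictions satisfy (10), since $\gamma_e$ is superadditive on $[0,\infty)$. The discarded parts total at most $2mb_e/M$ on edge $e$, so they contribute at most $2m^3\mathrm{OPT}/M=\mathrm{OPT}/2$.

Conversely, let $(y^j)$ satisfy (10), and put $\Delta=\sum_j\sum_{e\in I}y_e^j\chi^e$. This vector has the same objective value. On an edge $e$ of class $i$, it equals $y^i_e+y^{i-1}_e$ plus an error of at most $2m^2b_e/M\le b_e/m$. By convexity, $\Delta/3$ is feasible.

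So it suffices to solve (10). Absorb the caps into the functions $\gamma_e$, and rescale the $j$-th minor by $M^{-j}$. We obtain one problem of the original form, on at most $2m$ edges, with all thresholds in $[1/(2m),mM]$.

**Passing to a network.** Let $k_*=\lceil\log_2m\rceil$. Replace each edge $e$ by parallel copies indexed by $0\le k\le k_*$. By convexity, $\gamma_e(t)\le2^{-k}|t|/t_{e,k}$ for $|t|\le t_{e,k}$, and the reverse inequality holds for $|t|>t_{e,k}$.

*Cut space.* Give copy $k$ length $t_{e,k}$ and capacity $2^{-k}/t_{e,k}$. If $Bx$ is feasible, then $\mathcal E(x)\le k_*+1$, so $\|Bx\|_*\le k_*+2$ by (9).

Conversely, suppose $\|Bx\|_*\le1$. Then $\mathcal E(x)\le1$, and so $|\nabla_ex|/2\le t_{e,0}$. If $t_{e,k+1}<|\nabla_ex|/2\le t_{e,k}$, copy $k+1$ has energy at least $2^{-k-1}\ge\gamma_e(\nabla_ex/2)/2$. If $|\nabla_ex|/2\le t_{e,k_*}$, then $\gamma_e(\nabla_ex/2)\le1/m$. Hence $\sum_e\gamma_e(\nabla_ex/2)\le4$, and $Bx/8$ is feasible. The objective is $\langle d,x\rangle$ for some $d\in\operatorname{im}B^\top$, so task (a) of Corollary B.3 gives an $O(\log m)$-approximation.

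*Cycle space.* Give copy $k$ capacity $t_{e,k}$ and length $2^{-k}/t_{e,k}$. Given a feasible $\Delta$, send $\Delta_e$ along the last copy with $|\Delta_e|\le t_{e,k}$. This costs at most $2\gamma_e(\Delta_e)+1/m$, so the resulting circulation has norm at most $4$.

Conversely, given a circulation of norm at most $1$, average it over the copies of each edge. The result is feasible by convexity. Give every copy the objective coefficient of its edge. Then task (b) of Corollary B.3 gives an $O(\log m)$-approximation.

In both cases the network is $m^{O(1)}$-bounded and has $O(m\log m)$ edges, so the algorithm is fast. ∎
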